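\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}

\title{Quasiconvex gradient norm minimization can be accelerated,\\ but only by randomized methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On smooth convex problems, a gradient of norm $\epsilon$ can be found with $\mathcal O(\epsilon^{-1})$ oracle calls, given a bound on the initial function residual. Without convexity, the $\mathcal O(\epsilon^{-2})$ complexity of the Gradient Method is optimal. In this work we ask whether convexity of the level sets alone permits acceleration, and find that the answer depends on whether the method may use randomness. We introduce a template for building smooth quasiconvex functions and use it to show that every deterministic first-order method needs $\Omega(\epsilon^{-2}/\ln^5(1/\epsilon))$ calls, even when all stationary points are global minimizers. This determines the deterministic complexity up to a logarithmic factor. We then construct a randomized method that needs $\mathcal O(\epsilon^{-5/3-\gamma})$ calls in expectation, for any fixed $\gamma>0$. The latter bound is dimension-free and requires neither a growth condition nor higher-order smoothness.
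\end{abstract}

\section{Introduction}

The gradient norm is the one standard measure of progress that a first-order method can observe directly, and it remains meaningful when the objective is not convex. Suppose that the gradient is $L$-Lipschitz and that the initial function residual is at most $\Delta$. The cost of reaching a gradient norm of $\epsilon$ is then governed by the single quantity
\[
\kappa = L\Delta/\epsilon^2 .
\]

For convex objectives this cost is of order $\sqrt\kappa$. Regularization attains it up to a logarithm~\cite{Nes12}, OGM-G removes the logarithm~\cite{KF}, and a matching lower bound is given in~\cite{CDHS2}. Later work covers composite problems~\cite{LPR} and unknown parameters~\cite{LOZ}. Florea~\cite{Flo}, whose paper is our starting point, derives OGM-G and its composite counterpart from one template by summing convexity inequalities with suitable weights. More recently, OGM-G has been proved exactly optimal among fixed-step methods~\cite{GJP}, and the limits of horizon-free last-iterate guarantees have been identified~\cite{VG}.

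For general smooth objectives the cost is of order $\kappa$. The Gradient Method attains it, and no method, deterministic or randomized, does better in high dimension~\cite{CDHS1}.

Convexity thus provides two benefits: it makes the global optimum accessible and it allows acceleration. The first needs only \emph{quasiconvexity}, that is, convexity of the level sets. Normalized gradient steps minimize any smooth quasiconvex function that has a minimizer~\cite{Nes84,HLS}. It is natural to ask whether the second benefit survives as well.

The published results known to us do not improve on the Gradient Method for this class, nor do they rule out the convex rate. The inequalities summed in~\cite{Flo} relate gradients to differences of function values, whereas quasiconvexity gives only a sign. Regularization is also unavailable, because adding a quadratic can destroy quasiconvexity. Acceleration is known for quasar-convex functions~\cite{GGK,HSS}, but that class keeps a quantitative inequality between the gradient and the residual. It is impossible under the Polyak--\L{}ojasiewicz condition alone~\cite{YFL}, but that condition does not require convex level sets.

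In this work we show that acceleration is possible on smooth quasiconvex problems if and only if the method is allowed to be randomized.
\begin{itemize}
\item Every deterministic first-order method needs $\Omega(\kappa/\ln^5\kappa)$ oracle calls (Theorem~\ref{thm:lower}). No form of momentum, memory, restart or line-search gains more than a logarithmic factor over the Gradient Method.
\item For every $\beta>5/6$, a randomized method needs $\mathcal O(\kappa^{\beta})$ calls in expectation, in every dimension (Theorem~\ref{thm:upper}).
\end{itemize}
Randomness is known to be essential in \emph{nonsmooth} nonconvex optimization~\cite{JKLSZ,Kor}, and its effect on smooth problems has been studied in \emph{fixed dimension}~\cite{Fix}. The polynomial separation proved here holds for smooth functions, exact gradients and dimension-free bounds.

Both results come from one geometric picture. As the level decreases, each supporting hyperplane of the level set recedes. Where it recedes slowly the function is steep, and one gradient step from there makes large progress. The hyperplanes cannot all recede quickly unless the function is nearly flat somewhere, so a randomly chosen one is likely to be steep. Against a deterministic method, however, an adversary can speed up exactly those hyperplanes that the method inspects.

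\section{Problem formulation and bounds}

\subsection{Smooth quasiconvex minimization}

Let $\mathbb E$ be a finite-dimensional Euclidean space. We consider functions $f:\mathbb E\to\mathbb R$ whose level sets $\{f\le v\}$ are convex, whose gradient $f'$ is $L$-Lipschitz, and which satisfy $f(x_0)-\inf f\le\Delta$ at the starting point $x_0$. The goal is to find a point $x$ with $\|f'(x)\|\le\epsilon$.

An oracle call at $x$ returns $f(x)$ and $f'(x)$. A deterministic method may choose each oracle point as an arbitrary function of the earlier answers and of $L$, $\Delta$ and $\epsilon$. A randomized method may also use random choices, made independently of $f$. We count the output as an oracle point. Rescaling the argument and the values of $f$ leaves $\kappa$ unchanged and lets us give $L$ and $\epsilon$ any positive values.

\subsection{The available bounds}

Quasiconvexity and smoothness give, respectively,
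\begin{gather}
f(z)\le f(y)\ \Longrightarrow\ \ip{f'(y)}{z-y}\le0, \label{eq:qc}\\
f(z)\le f(y)+\ip{f'(y)}{z-y}+\tfrac L2\|z-y\|^2. \label{eq:smooth}
\end{gather}
By \eqref{eq:smooth}, the Gradient Method needs $\mathcal O(1+\kappa)$ calls.

We will also use the normalized gradient method~\cite{Nes84}. Given $r>0$ and an integer $m\ge1$, it sets $y_1=x_0$ and
\begin{equation}\label{eq:ngm}
n_i=\frac{f'(y_i)}{\|f'(y_i)\|},\qquad y_{i+1}=y_i-\frac r{\sqrt m}\,n_i,\qquad i=1,\dots,m.
\end{equation}
We call the affine functions $\ell_i(z)=\ip{n_i}{y_i-z}$ \emph{cuts}. By \eqref{eq:qc}, $\ell_i(z)\ge0$ whenever $f(z)\le f(y_i)$. For every $z\in\mathbb E$ we have
\begin{equation}\label{eq:fejer}
\|y_{i+1}-z\|^2=\|y_i-z\|^2-\frac{2r}{\sqrt m}\,\ell_i(z)+\frac{r^2}m,
\end{equation}
and summation gives
\begin{equation}\label{eq:regret}
\frac1m\sum_{i=1}^m\ell_i(z)\le\frac{\|z-x_0\|^2+r^2}{2r\sqrt m}.
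\end{equation}

\section{A template for smooth quasiconvex functions}\label{sec:template}

Hard smooth convex functions are often obtained by smoothing nonsmooth ones. The usual smoothing operations do not preserve quasiconvexity, so we build the level sets directly through their support functions.

Throughout Sections~\ref{sec:template} and~\ref{sec:lower} we fix an integer $N\ge e^{10}$ and set
\[
\eta=\frac1{\ln N}\le\frac1{10},\qquad p=\frac12-\eta,\qquad Z=[1,1+\eta],\qquad \bar V=5\sqrt{\ln N}.
\]
We write $\mathbb S$ for the set of unit vectors in $\mathbb R^N$ with nonnegative entries, and $(\cdot)_+$ for the entrywise positive part. The letter $C$ denotes absolute constants.

\subsection{The construction}

The input of the template is a curve $D:\mathbb R\to\mathbb R^N$ with measurable velocity $V$, normalized by $D_i(t)=\int_{i-1}^tV_i$. We call the curve \emph{admissible} if
\begin{itemize}
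\item[(A1)] $V_i(t)\ge N^{-1/2}$ and $\|V(t)\|\le\bar V$ for all $i$ and $t$;
\item[(A2)] $\tau\mapsto(D_i(a+\tau)-D_i(a))/\sqrt\tau$ is nondecreasing on $(0,\infty)$ for all $i$ and $a$.
\end{itemize}
The orthant $\{x\le-D(a)\}$ is a rough version of the level set at level $-a$. We round it by taking the convex hull of the later orthants, the one at time $t$ being enlarged by a ball of radius $z(t-a)^p$, and then averaging over $z\in Z$. Formally, for $n\in\mathbb S$ let $U_n(t)=\ip n{D(t)}$ and
\begin{equation}\label{eq:sigma}
\psi_n(a,z)=\max_{t\ge a}\big\{z(t-a)^p-U_n(t)\big\},\qquad
\sigma_n(a)=\frac1\eta\int_Z\psi_n(a,z)\,dz.
\end{equation}
By (A1), the slopes of $U_n$ lie in $[N^{-1/2},\bar V]$. Substituting $t=a+\tau$ shows that the slopes of $-\psi_n(\cdot,z)$ and $-\sigma_n$ lie in the same interval. Hence $\sigma_n$ is a decreasing bijection of $\mathbb R$, and $\phi_n=-\sigma_n^{-1}$ is increasing and $\sqrt N$-Lipschitz. The output of the template is
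\begin{equation}\label{eq:h}
h(x)=\max_{n\in\mathbb S}\phi_n(\ip nx),\qquad x\in\mathbb R^N.
\end{equation}
This function is quasiconvex because
\begin{equation}\label{eq:level}
h(x)\le-a\iff\ip nx\le\sigma_n(a)\ \text{ for all } n\in\mathbb S.
\end{equation}

The exponent $p$ is chosen just below the exponent $1/2$ of (A2). This confines all maximizers in \eqref{eq:sigma} to nearly the same scale.

\begin{lemma}\label{lem:scale}
For every $n\in\mathbb S$ and $a\in\mathbb R$ there is a unique $T>0$ with $U_n(a+T)-U_n(a)=T^p$. It is continuous in $a$ and satisfies $T\le N$. For every $z\in Z$, every maximizer $t$ in \eqref{eq:sigma} satisfies
\[
\eta^2T/20\le t-a\le eT.
\]
\end{lemma}
\begin{proof}
Let $r(\tau)=(U_n(a+\tau)-U_n(a))/\tau^p$. By (A2), $r(\tau)\tau^{-\eta}$ is positive and nondecreasing. Thus $r$ increases strictly from $0$ to $\infty$, and it is jointly continuous in $(a,\tau)$. This gives the existence, uniqueness and continuity of $T$. By (A1) we have $r(N)\ge1$, so $T\le N$.

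Up to an additive constant, the expression maximized in \eqref{eq:sigma} is $\tau^p(z-r(\tau))$. Since $r(T/e)\le e^{-\eta}$, its maximum is at least
\[
e^{-1/2}(1-e^{-\eta})T^p\ge0.55\,\eta T^p.
\]
A maximizer $\tau\ge T$ therefore satisfies $(\tau/T)^\eta\le r(\tau)<z\le e^\eta$, which is the upper bound. Every maximizer also satisfies $1.1\,\tau^p\ge0.55\,\eta T^p$. Using $\eta\le1/10$, we get $\tau/T\ge(\eta/2)^{1/p}\ge(\eta/2)^{2+5\eta}\ge\eta^2/20$.
\end{proof}

In particular, $t$ may be restricted to $[a,a+eN]$ in \eqref{eq:sigma}. It follows that $\sigma_n(a)$ and $\phi_n(\xi)$ are jointly continuous in their two variables, so the maximum in \eqref{eq:h} is attained. We call a vector $n$ attaining it \emph{active} at $x$.

\subsection{Smoothness}

We bound the curvature of $h$ from below and from above separately, as is done for the Lasry--Lions regularization~\cite{LL}. The lower bound comes from the averaging over $z$.

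\begin{lemma}\label{lem:semiconvex}
The function $\sigma_n$ is continuously differentiable, with
\begin{equation}\label{eq:speed}
w_n(a):=-\sigma_n'(a)=\frac1\eta\int_Z zp\,\tau(a,z)^{p-1}\,dz,
\end{equation}
where $a+\tau(a,z)$ is any maximizer in \eqref{eq:sigma}. Moreover, $\phi_n(\xi)+\frac\Lambda2\xi^2$ is convex for $\Lambda=C\eta^{-4}$.
\end{lemma}
\begin{proof}
We use the following comparison: if $G_1-G_2$ is strictly increasing on an interval, then every maximizer of $G_1$ on that interval is at least as large as every maximizer of $G_2$. It shows that the maximizers in \eqref{eq:sigma} are monotone in $z$. For fixed $a$, the maximizer is therefore unique for all but countably many $z$.

Fix $a$, take $T$ from Lemma~\ref{lem:scale}, and let $\tau_0=\eta^2T/21$. For all $a'$ near $a$, the maximizers for $\psi_n(a',z)$ lie in $I=[a+\tau_0,a+3T]$. Whenever the maximizer at $(a,z)$ is unique, Danskin's theorem gives $\partial_a\psi_n(a,z)=-zp\,\tau(a,z)^{p-1}$, and $\tau(\cdot,z)$ is continuous at $a$. Dominated convergence yields \eqref{eq:speed} and the continuity of $w_n$. We record that
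\begin{equation}\label{eq:wbounds}
p\,(eT)^{p-1}\le w_n(a)\le\tau_0^{p-1},\qquad T^{2\eta}\le N^{2\eta}=e^2.
\end{equation}

Let $\delta>0$ be small and $\alpha=1+2\delta/\tau_0$. On $I$ we have $(t-a-\delta)^{p-1}<\alpha(t-a)^{p-1}$, so $\alpha z(t-a)^p-z(t-a-\delta)^p$ is strictly increasing in $t$. The comparison gives $\tau(a+\delta,z)\le\tau(a,\alpha z)$ whenever $z,\alpha z\in Z$. After a change of variables in \eqref{eq:speed}, we obtain
\[
w_n(a+\delta)\ge\frac1{\eta\alpha^2}\int_\alpha^{1+\eta}zp\,\tau(a,z)^{p-1}dz
\ge\frac1{\alpha^2}\Big(w_n(a)-\frac{\alpha-1}\eta\,\tau_0^{p-1}\Big).
\]
Together with \eqref{eq:wbounds}, this implies
\[
\liminf_{\delta\downarrow0}\frac{w_n(a+\delta)-w_n(a)}\delta
\ge-\frac3\eta\,\tau_0^{p-2}
\ge-C\eta^{-4-2\eta}\,T^{2\eta}\,w_n(a)^3
\ge-\Lambda\,w_n(a)^3 .
\]
The continuous function $1/w_n+\Lambda\sigma_n$ thus has a nonpositive upper right Dini derivative everywhere, so it is nonincreasing. At $\xi=\sigma_n(a)$ it equals $\phi_n'(\xi)+\Lambda\xi$. Since $\sigma_n$ is decreasing, the latter expression is nondecreasing in $\xi$.
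\end{proof}

For the upper bound we need a description of the level sets from the inside. Let $\Pi_a$ be the set of probability measures on $Z\times[a,a+eN]$ whose first marginal is uniform. For $\pi\in\Pi_a$ we define
\[
D_\pi=\int D(t)\,d\pi,\qquad \rho_\pi(a')=\int z(t-a')^p\,d\pi,
\]
where $a'$ is any number with $a'\le t$ on the support of $\pi$. By \eqref{eq:sigma}, $\rho_\pi(a')-\ip n{D_\pi}\le\sigma_n(a')$ for all $n\in\mathbb S$. Hence \eqref{eq:level} gives
\begin{equation}\label{eq:inner}
\|(y+D_\pi)_+\|\le\rho_\pi(a')\ \Longrightarrow\ h(y)\le-a'.
\end{equation}

\begin{lemma}\label{lem:ball}
Let $h(x)=-a$ and let $n$ be active at $x$. There is a $\pi\in\Pi_a$ such that
\[
(x+D_\pi)_+=\rho_\pi(a)\,n
\]
and such that, $\pi$-almost surely, $t$ is a maximizer for $\psi_n(a,z)$.
\end{lemma}
\begin{proof}
Consider $\Theta(\nu,\pi)=\ip\nu{x+D_\pi}-\|\nu\|\rho_\pi(a)$ for $\nu\ge0$, $\|\nu\|\le1$ and $\pi\in\Pi_a$. It is concave and continuous in $\nu$, and affine and weakly continuous in $\pi$. Both domains are convex and compact.

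For $\nu\in\mathbb S$, take the measure $\pi$ carried by a monotone selection of maximizers for $\psi_\nu(a,\cdot)$. Then $\Theta(\nu,\pi)=\ip\nu x-\sigma_\nu(a)\le0$. By homogeneity, $\max_\nu\min_\pi\Theta\le0$. The minimax theorem~\cite{Sion} provides a single $\pi$ with $\Theta(\cdot,\pi)\le0$, that is, $\|(x+D_\pi)_+\|\le\rho_\pi(a)$. For the active vector $n$ we then have
\[
\sigma_n(a)=\ip nx\le\ip n{(x+D_\pi)_+}-\ip n{D_\pi}\le\rho_\pi(a)-\ip n{D_\pi}\le\sigma_n(a).
\]
All three inequalities are equalities. The second gives the formula for $(x+D_\pi)_+$, and the third gives the claim about maximizers.
\end{proof}

\begin{proposition}\label{prop:smooth}
For every admissible curve, $h$ is quasiconvex and has a $C\ln^4N$-Lipschitz gradient. If $h(x)=-a$ and $n$ is active at $x$, then $h'(x)=n/w_n(a)$. In particular, $1/\bar V\le\|h'(x)\|\le\sqrt N$ for all $x$.
\end{proposition}
\begin{proof}
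By Lemma~\ref{lem:semiconvex} and \eqref{eq:h}, $h+\frac\Lambda2\|\cdot\|^2$ is convex.

Fix $x$, take $\pi$ from Lemma~\ref{lem:ball}, and write $\rho=\rho_\pi(a)$ and $w=w_n(a)$. On the support of $\pi$ we have $t-a\ge\tau_0$, with $\tau_0$ as in the proof of Lemma~\ref{lem:semiconvex}. Thus $\rho_\pi$ is smooth near $a$, and
\[
\rho_\pi'(a)=-w,\qquad|\rho_\pi''(a)|\le w/\tau_0,\qquad\rho\ge w\tau_0.
\]
Entrywise we have $y+D_\pi\le y-x+\rho n$. Therefore \eqref{eq:inner} gives, for $y$ near $x$,
\[
h(y)\le\bar h(y):=-\rho_\pi^{-1}\big(\|y-x+\rho n\|\big),
\]
with equality at $y=x$. The function $\bar h$ is smooth near $x$ and radial. Its Hessian at $x$ has the eigenvalues $|\rho_\pi''(a)|/w^3$ and $1/(\rho w)$. By \eqref{eq:wbounds}, both are at most $1/(\tau_0w^2)\le C\eta^{-2}T^{2\eta}$. This is at most $\Lambda$ after enlarging the absolute constant in $\Lambda$.

It follows that $h-\frac\Lambda2\|\cdot\|^2$ is concave. Otherwise, for some $\delta>0$, the difference between $h-\frac{\Lambda+\delta}2\|\cdot\|^2$ and its chord would have an interior minimum on some segment. Replacing $h$ by its majorant at that point would give a smooth function with a local minimum and a negative second derivative.

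A function for which $\frac\Lambda2\|\cdot\|^2\pm h$ are both convex has a $\Lambda$-Lipschitz gradient. Finally, $\phi_n(\ip n\cdot)$ touches $h$ from below at $x$, which gives the formula for $h'(x)$.
\end{proof}

\section{Deterministic methods cannot accelerate}\label{sec:lower}

\subsection{Building a resisting oracle}

We now instantiate the template adaptively. In response to the $k$th oracle call, the adversary gives the curve a pulse during the time interval $(k-1,k]$, in the direction that the call inspects. Condition (A2) forces each pulse to leave a tail that decays like the inverse square root of its age. We combine the tails so that their \emph{squares} add, which keeps the total speed logarithmic.

For a bounded measurable $\mu\ge0$, define the one-sided maximal function
\[
\mathcal M\mu(t)=\sup_{s<t}\frac1{t-s}\int_s^t\mu.
\]
We need a one-sided form of the Coifman--Rochberg lemma~\cite{CR} (see~\cite{Saw} for one-sided weights). The exact constant matters here, so we include a proof in Appendix~\ref{app:max}.

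\begin{lemma}\label{lem:max}
For all $a<t$ we have $\int_a^t\sqrt{\mathcal M\mu}\le2(t-a)\sqrt{\mathcal M\mu(t)}$.
\end{lemma}

Let $\chi_k$ be the indicator of $(k-1,k]$. Given \emph{pulses} $\nu^1,\dots,\nu^N\in\mathbb S\cup\{0\}$, we set
\begin{equation}\label{eq:curve}
\mu_i=\frac1N+\chi_i+\sum_{k=1}^N(\nu^k_i)^2\chi_k,\qquad V_i=3\sqrt{\mathcal M\mu_i},\qquad i=1,\dots,N.
\end{equation}
The values $V(t)$ for $t\le k$ depend only on $\nu^1,\dots,\nu^k$.

\begin{lemma}\label{lem:adm}
The curve given by \eqref{eq:curve} is admissible. Moreover, with $u=t-k+1$,
\begin{equation}\label{eq:tails}
D_k(t)\ge3\min\{u,\sqrt u\}\quad(u\ge0),\qquad V(t)\ge3u^{-1/2}\nu^k\quad(u\ge1).
\end{equation}
\end{lemma}
\begin{proof}
We have $\mathcal M\chi_k(t)=\min\{1,1/u\}$ for $u>0$, and $\mathcal M\chi_k(t)=0$ otherwise. The monotonicity of $\mathcal M$ gives \eqref{eq:tails} and $V_i\ge N^{-1/2}$. Its sublinearity gives
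\[
\|V(t)\|^2\le9\Big(1+2\sum_{k=1}^N\mathcal M\chi_k(t)\Big)\le9(5+2\ln N)\le\bar V^2.
\]
This proves (A1). By Lemma~\ref{lem:max}, $D_i(a+\tau)-D_i(a)\le2\tau V_i(a+\tau)$. The locally Lipschitz ratio in (A2) therefore has a nonnegative derivative almost everywhere.
\end{proof}

The next result is the core of the lower bound. One well-chosen pulse makes the answer to a call independent of all later pulses.

\begin{proposition}\label{prop:resist}
Let $\nu^1,\dots,\nu^{k-1}$ be fixed and let $x\in\mathbb R^N$ satisfy $x_i=0$ for $i\ge k$. There is a $\nu^k\in\mathbb S$ for which $h(x)$ and $h'(x)$ do not depend on $\nu^{k+1},\dots,\nu^N$. Furthermore, $h(x)>-k$ and $(h'(x))_i=0$ for $i>k$.
\end{proposition}
\begin{proof}
We keep the notation $u=t-k+1$. For any pulses, $z\in Z$ and $u\ge1/2$, \eqref{eq:tails} gives
\[
D_k(t)\ge1.5\max\{1,\sqrt u\},\qquad z(u-1/2)^p\le1.1\max\{1,\sqrt u\}.
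\]
For the $k$th coordinate vector $e_k$ we thus have $\sigma_{e_k}(k-1/2)<0=x_k$. By \eqref{eq:level}, $h(x)>-(k-1/2)$.

\emph{Choice of the pulse.} Set the later pulses to zero and consider the map
\[
\mathbb S\ni\nu^k\ \longmapsto\ h'(x)/\|h'(x)\|\in\mathbb S.
\]
The operator $\mathcal M$ is nonexpansive in the supremum norm. Hence $D$, then $\sigma$ and then $h$ depend continuously on $\nu^k$, uniformly on compact sets. Because all the functions $h$ share one gradient Lipschitz constant, $h'(x)$ is continuous in $\nu^k$ as well. The set $\mathbb S$ is homeomorphic to a simplex, so Brouwer's theorem gives a fixed point $\nu^k=n$. By Proposition~\ref{prop:smooth}, $n$ is active at $x$. Let $a=-h(x)<k-1/2$.

\emph{The maximizers do not exceed $k$.} For any choice of the later pulses and any $t\ge k$, we have $\ip n{V(t)}\ge3u^{-1/2}$ by \eqref{eq:tails}. On the other hand, $t-a\ge u/2$, so
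\[
zp(t-a)^{p-1}\le1.1\,u^{-1/2}.
\]
The expression maximized in $\psi_n(a,z)$ is therefore strictly decreasing for $t\ge k$.

\emph{Support of the gradient.} Take $\pi$ from Lemma~\ref{lem:ball}, with the later pulses still zero. It is carried by $t\le k$. For $i>k$ and $t\le k$ we have $D_i(t)\le0$, while $x_i=0$. Thus $\rho_\pi(a)n=(x+D_\pi)_+$ vanishes in all coordinates $i>k$.

\emph{Independence of the later pulses.} Now choose the later pulses arbitrarily, and mark the resulting objects with a tilde. For $t\le k$ we have $\tilde D_i(t)=D_i(t)$ if $i\le k$, and $\tilde D_i(t)\le0$ if $i>k$. Hence $(x+\tilde D_\pi)_+=(x+D_\pi)_+$, and \eqref{eq:inner} gives $\tilde h(x)\le-a$.

Since $n$ is supported on the first $k$ coordinates, $\tilde U_n=U_n$ on $t\le k$. The problems defining $\psi_n(a,z)$ and $\tilde\psi_n(a,z)$ thus have the same values and the same maximizers. It follows that $\tilde\sigma_n(a)=\sigma_n(a)=\ip nx$ and, by \eqref{eq:speed}, $\tilde w_n(a)=w_n(a)$. Therefore $\tilde h(x)=-a$, the vector $n$ is active for $\tilde h$, and $\tilde h'(x)=h'(x)$.
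\end{proof}

\subsection{Complexity analysis}

It remains to bound the function from below and to hide its coordinates. For the latter we use the classical resisting rotation~\cite{NY,CDHS1}.

\begin{theorem}\label{thm:lower}
There are absolute constants $c,\kappa_0>0$ with the following property. Let $\kappa=L\Delta/\epsilon^2\ge\kappa_0$, $N=\lfloor c\kappa/\ln^5\kappa\rfloor$ and $\dim\mathbb E\ge2N$. For every deterministic first-order method there is a quasiconvex $f$ with $L$-Lipschitz gradient and $f(x_0)-\min f\le\Delta$ such that $\|f'\|>\epsilon$ at each of the first $N$ oracle points. Every stationary point of $f$ is a global minimizer.
\end{theorem}
\begin{proof}
We may take $x_0=0$. Define $\zeta:\mathbb R\to\mathbb R$ by $\zeta(0)=0$ and $\zeta'(v)=\min\{1,(v+2N)_+/N\}$. Then $\zeta(v)=v$ for $v\ge-N$, and $\zeta(v)=-3N/2$ for $v\le-2N$. For a matrix $Q$ with orthonormal columns $q_1,\dots,q_N\in\mathbb E$, let
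\[
f(y)=\zeta\big(h(Q^\top y)\big).
\]
This function is quasiconvex. As $0\le\zeta'\le1$, $\zeta'$ is $1/N$-Lipschitz and $\|h'\|^2\le N$, its gradient is Lipschitz with constant $\hat L=C\ln^4N$.

Taking $t=a$ in \eqref{eq:sigma} gives $\sigma_n(a)\ge-U_n(a)$. Since $D(0)\le0$, this implies $h(0)\le0$. It also implies $h(-D(2N))\le-2N$. Hence $f$ attains its minimum at $-QD(2N)$, and $f(0)-\min f\le3N/2$. Because $h'$ never vanishes, $f'$ vanishes only where $h\le-2N$, that is, at minimizers.

We choose $Q$ and the pulses during the run. When the method submits $y_k$, we pick a unit vector $q_k$ orthogonal to $y_1,\dots,y_k$ and $q_1,\dots,q_{k-1}$. All later columns will also be orthogonal to $y_k$. The vector $x=Q^\top y_k$ is thus already determined and satisfies $x_i=0$ for $i\ge k$. We pick $\nu^k$ by Proposition~\ref{prop:resist}. Since $h(x)>-N$, the answer is $f(y_k)=h(x)$ and $f'(y_k)=Qh'(x)$. It involves neither later pulses nor later columns, so it is the true answer for the final function.

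By Proposition~\ref{prop:smooth}, $\|f'(y_k)\|\ge1/\bar V>\hat\epsilon:=1/(6\sqrt{\ln N})$ for all $k\le N$. The instance satisfies
\[
\hat L\cdot\tfrac32N/\hat\epsilon^2\le CN\ln^5N\le\kappa
\]
if $c$ is small enough, and $N\ge e^{10}$ if $\kappa_0$ is large enough. Rescaling completes the proof.
\end{proof}

\section{Efficiently minimizing the gradient norm with randomization}\label{sec:upper}

The adversary above can afford to speed up only the directions that are inspected. We now turn this limitation into a method.

We scale the problem so that $L=\epsilon=1$, and hence $\Delta=\kappa$. As soon as any oracle call returns a gradient of norm at most $1$, the entire method \emph{halts} and outputs that point. All guarantees on values returned by subroutines refer to runs that have not halted.

\subsection{Moving along a level set}

Our first task is to maximize a linear function $\ip n\cdot$, with $\|n\|=1$, approximately over the intersection of a level set $\{f\le v\}$ and a closed ball $B$ of radius $R$. This is a convex problem. It can be accelerated if the level is allowed to rise slightly.

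Algorithm~\ref{alg:push} couples a primal and a dual sequence in the manner of~\cite{AO}, and locates the coupling point by bisection as in~\cite{HSS}. It takes a target increase $\xi$ and a step length $\rho\in(0,\xi]$, and uses
\[
P=6\xi/\rho,\qquad M=\big\lfloor P+4R\sqrt P/\xi\big\rfloor+1.
\]

\begin{algorithm}[h]
\caption{$\mathrm{Push}(x,v,n,B,\xi,\rho)$}\label{alg:push}
\begin{algorithmic}[1]
\STATE $b=\ip nx$, \ $H=\{u\in B:\ip nu=b+2\xi\}$
\STATE \textbf{if} $H=\emptyset$ \textbf{then return} $x$ \textbf{else} choose any $u\in H$
\FOR{$M$ iterations}
\STATE \textbf{if} $\ip nx\ge b+\xi$ \textbf{then return} $x$\label{ln:ret1}
\STATE $\bar v=\max\{v,f(x)\}$
\STATE \textbf{if} $f(u-\xi n)\le\bar v$ \textbf{then return} $u-\xi n$\label{ln:ret2}
\STATE Bisect $[x,u-\xi n]$ to find $y',y$ with $f(y')\le\bar v<f(y)$ and $\|y-y'\|\le\rho/\sqrt M$
\STATE $\nu=f'(y)/\|f'(y)\|$, \ $\theta=\|\nu-n\|$
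\STATE $x:=y'+\rho(n-\nu)$
\STATE \textbf{if} $0<\theta\le1$ \textbf{then} replace $u$ by the projection of $u-\frac\xi{2\theta^2}(\nu-n)$ onto $H$
\ENDFOR
\STATE \textbf{return} $x$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:push}
For an input $x$, the output $x^+$ of Algorithm~\ref{alg:push} satisfies:
\begin{itemize}
\item[(i)] $\ip n{x^+}\ge b$, and $\ip n{x^+}\ge b+\xi$ if $H$ contains a point $z$ with $f(z)\le v$;
\item[(ii)] $f(x^+)\le\max\{v,f(x)\}+7\rho\xi$;
\item[(iii)] $\dist(x^+,B)\le\max\{\xi,\dist(x,B)\}+\sqrt{6\rho\xi M}$.
\end{itemize}
\end{lemma}
\begin{proof}
In a completed iteration, $\ip n{u-\xi n}=b+\xi>\ip nx$. Hence $\ip n{y'}\ge\ip nx$, and the iteration increases $\ip nx$ by at least $\rho\ip n{n-\nu}=\rho\theta^2/2$. The total increase before the last completed iteration is less than $\xi$, and $\theta\le2$. Summing over completed iterations gives
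\begin{equation}\label{eq:theta}
\sum\theta^2\le2\xi/\rho+4\le P.
\end{equation}

Because $\ip{f'(y)}{n-\nu}\le0$, \eqref{eq:smooth} yields
\[
f(y'+\rho(n-\nu))\le\bar v+\rho\theta\|y-y'\|+\frac{\rho^2\theta^2}2\le\bar v+\rho^2\theta^2+\frac{\rho^2}{2M}.
\]
Together with \eqref{eq:theta}, this proves (ii). Each iteration increases $\max\{\xi,\dist(x,B)\}$ by at most $\rho\theta$, and $\rho\sum\theta\le\rho\sqrt{MP}$. This proves (iii).

The first claim in (i) holds because $\ip nx$ never decreases. For the second, let $z\in H$ with $f(z)\le v$. By \eqref{eq:qc}, $\ip\nu{z-y}\le0$ and $\ip\nu{x-y}\le0$. As $y\ne x$ lies on $[x,u-\xi n]$, the latter gives $\ip\nu{u-\xi n-y}\ge0$. Since $\ip n{u-z}=0$, we obtain
\[
\ip{\nu-n}{u-z}\ge\xi\ip\nu n=\xi(1-\theta^2/2).
\]
Thus $\theta>0$, and every iteration with $\theta\le1$ decreases $\|u-z\|^2$ by at least $\xi^2/(4\theta^2)$. Over these iterations, $\sum\theta^{-2}\le16R^2/\xi^2$. By \eqref{eq:theta} and the Cauchy--Schwarz inequality, there are at most $4R\sqrt P/\xi$ of them. At most $P$ iterations have $\theta>1$. Fewer than $M$ iterations are therefore completed, so the algorithm returns in line~\ref{ln:ret1} or line~\ref{ln:ret2}.
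\end{proof}

We apply Algorithm~\ref{alg:push} with geometrically decreasing targets. Let $K$ be a large number and assume that
\begin{equation}\label{eq:params}
d=K^{7/12},\qquad K^{3/8}\le s\le K^{1/2},\qquad K\le R\le4K^{25/24}.
\end{equation}
Let $\xi_l=(2/3)^ld$, and let $J$ be the number of indices $l\ge0$ with $\xi_l\ge s/3$. The procedure $\mathrm{Climb}(x,v,n,B,s)$ performs
\[
x:=\mathrm{Push}\big(x,v,n,B,\xi_l,\rho_l\big),\qquad\rho_l=\frac{s^2}{9J\xi_l}\le\xi_l,\qquad l=0,\dots,J-1,
\]
and returns the last point.

\begin{proposition}\label{prop:climb}
There is an absolute constant $K_*$ such that the following holds under \eqref{eq:params} for $K\ge K_*$. Let $x\in B$ and $f(x)\le v$, and suppose that
\[
b_*:=\max\{\ip nz:z\in B,\ f(z)\le v\}\le\ip nx+3d.
\]
Then Climb makes $\mathcal O((R/s)\ln^3K)$ oracle calls and returns a point $y$ with
\[
\ip ny\ge b_*-s,\qquad f(y)\le v+s^2,\qquad\dist(y,B)\le s^2.
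\]
\end{proposition}
\begin{proof}
We claim that the gap $b_*-\ip nx$ is at most $3\xi_l$ before call $l$. If the gap is less than $2\xi_l=3\xi_{l+1}$, it remains so by Lemma~\ref{lem:push}(i). Otherwise, the segment from the initial point to a maximizer lies in $B\cap\{f\le v\}$ and meets $H$. The gap then decreases by at least $\xi_l$. This proves the claim, and the final gap is at most $3\xi_J<s$.

By Lemma~\ref{lem:push}(ii), the level rises by at most $\sum_l7\rho_l\xi_l\le s^2$.

We have $J=\mathcal O(\ln K)$ and $d^2/s\le R$. In every call, therefore,
\[
M\le1+54Jd^2/s^2+4\sqrt{54J}\,R/s=\mathcal O(JR/s).
\]
Lemma~\ref{lem:push}(iii) and \eqref{eq:params} give
\[
\dist(y,B)\le d+\mathcal O\big(Js\sqrt{JR/s}\big)\le s^2\big(K^{-1/6}+\mathcal O(J^{3/2}K^{-1/24})\big)\le s^2
\]
for large $K$. The same bound holds for the intermediate points. All segment lengths and inverse tolerances are thus polynomial in $K$, so each bisection costs $\mathcal O(\ln K)$ calls.
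\end{proof}

\subsection{A randomized descent procedure}

Fix $\beta\in(5/6,1)$ and a power $q$ of $4$ with $q^{\beta-5/6}\ge256$. From now on, constants in $\mathcal O(\cdot)$ may depend on $\beta$. For $K_j=q^j$, we construct procedures $\mathcal D_j$ that, started at any point $x_0$, either halt or return a point $x$ with
\begin{equation}\label{eq:contract}
f(x)\le f(x_0)-K_j,\qquad\|x-x_0\|\le4^{j+1}K_j.
\end{equation}

Fix $j_0\ge4$ with $K_{j_0}\ge K_*$. For $j<j_0$, the procedure $\mathcal D_j$ takes $2K_j$ normalized gradient steps of length $1$. Each step decreases $f$ by at least $1/2$, so \eqref{eq:contract} holds.

For $j\ge j_0$ we set $j'=\lceil3j/4\rceil\le j-1$ and
\begin{gather*}
K=K_j,\qquad\Gamma=4^j\le K^{(\beta-5/6)/4}\le K^{1/24},\qquad r=\Gamma K,\qquad d=K^{7/12},\\
m=\lceil81r^2/d^2\rceil,\qquad s_{\min}=\sqrt{K_{j'}}\ge K^{3/8},\qquad R_a=3r+\Gamma a .
\end{gather*}
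The procedure is listed in Algorithm~\ref{alg:descent}. It collects $m$ cuts and then calls Algorithm~\ref{alg:gain}, which modifies the shared current point $x$.

Algorithm~\ref{alg:gain} tries to lower the level by $s^2$. It climbs toward a random cut and tests whether the function is steep there. If not, we say that a \emph{failure} occurs at scale $s$, and the task is split into four smaller ones. The scales are $\sqrt K,\sqrt K/2,\dots,s_{\min}$, and there are at most $\log_2K$ of them.

\begin{algorithm}[h]
\caption{$\mathcal D_j(x_0)$ for $j\ge j_0$}\label{alg:descent}
\begin{algorithmic}[1]
\STATE $v_*=f(x_0)-K$
\FOR{$i=1,\dots,m$}
\STATE Compute $y_i$, $n_i$ and the cut $\ell_i$ by \eqref{eq:ngm}
\STATE \textbf{if} $\|y_i-x_0\|>3r$ \textbf{then go to} line~\ref{ln:fallback}\label{ln:far}
\STATE \textbf{if} $f(y_i)\le v_*$ \textbf{then return} $y_i$
\ENDFOR
\STATE Let $x$ be a point among $y_1,\dots,y_m$ of least value, and let $v_0=f(x)$
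\STATE Run $\mathrm{Gain}(0,\sqrt K)$ and \textbf{return} $x$
\STATE \emph{Fallback:} starting from $x_0$, apply $\mathcal D_{j-1}$ $q$ times and \textbf{return} the result\label{ln:fallback}
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[h]
\caption{$\mathrm{Gain}(a,s)$}\label{alg:gain}
\begin{algorithmic}[1]
\STATE \textbf{if} $f(x)\le v_*$ \textbf{then} return $x$ from $\mathcal D_j$\label{ln:done}
\STATE Draw $i$ uniformly among the indices with $\ell_i(x)\le2d$
\STATE $y=\mathrm{Climb}(x,v_0-a,n_i,B,s)$, where $B$ has center $x_0$ and radius $R_a$
\IF{$\|f'(y)\|\ge2s$}
\STATE $x:=y-2s\,f'(y)/\|f'(y)\|$
\ELSIF{the number of failures at scale $s$ now exceeds $29q(d/s)\log_2K$}
\STATE Abandon the calls of Gain and go to the fallback of $\mathcal D_j$
\ELSIF{$s>s_{\min}$}
\STATE Run $\mathrm{Gain}(a+ls^2/4,\,s/2)$ for $l=0,1,2,3$
\ELSE
\STATE $x:=\mathcal D_{j'}(x)$
\ENDIF
\end{algorithmic}
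\end{algorithm}

The cuts and the failure counters are local to each call of $\mathcal D_j$.

\begin{lemma}\label{lem:correct}
Every $\mathcal D_j$ ends after finitely many oracle calls and, unless it halts, satisfies \eqref{eq:contract}. In each random draw, at least $m/2$ indices are eligible.
\end{lemma}
\begin{proof}
We use induction on $j$; all loops are bounded. We claim that $\mathrm{Gain}(a,s)$ starts with
\begin{equation}\label{eq:inv}
f(x)\le v_0-a,\qquad\|x-x_0\|\le R_a,
\end{equation}
and, if it ends normally, establishes \eqref{eq:inv} with $a+s^2$ in place of $a$. This holds at the start of the first call. We always have $a+s^2\le K$, so all radii are at most $4r$.

By \eqref{eq:qc}, \eqref{eq:regret} and the choice of $m$,
\begin{equation}\label{eq:cuts}
\ell_i(z)\ge0\ \ (1\le i\le m),\qquad\frac1m\sum_{i=1}^m\ell_i(z)\le d
\end{equation}
whenever $f(z)\le v_0$ and $\|z-x_0\|\le4r$. Hence at least half of the indices are eligible. For such an index, $b_*-\ip{n_i}x\le\ell_i(x)\le2d$, so Proposition~\ref{prop:climb} applies.

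If $\|f'(y)\|\ge2s$, the gradient step decreases $f$ by at least $2s^2$. The new point then has value at most $v_0-a-s^2$, and its distance to $x_0$ is at most $R_a+s^2+2s\le R_{a+s^2}$. In the splitting branch the claim follows from the four smaller calls. In the last branch it follows from \eqref{eq:contract} for $\mathcal D_{j'}$, since $4^{j'+1}\le\Gamma$.

Every return before the fallback thus satisfies \eqref{eq:contract}. The fallback decreases $f$ by at least $qK_{j-1}=K$ within a distance of $q\,4^jK_{j-1}=r$.
\end{proof}

\subsection{Convergence analysis}

We call the input $x_0$ of $\mathcal D_j$ \emph{regular} if some point $z_*$ satisfies $\|z_*-x_0\|\le r$ and $f(z_*)\le v_*$. A fallback that returns produces such a point. Consequently, on an input that is not regular, the fallback always halts. On a regular input it is rarely used.

\begin{proposition}\label{prop:fallback}
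On a regular input, $\mathcal D_j$ enters its fallback with probability at most $1/q$.
\end{proposition}
\begin{proof}
As long as $f(y_i)>v_*$, we have $\ell_i(z_*)\ge0$. By \eqref{eq:fejer}, $\|y_i-z_*\|\le\sqrt2\,r$ throughout, so line~\ref{ln:far} of Algorithm~\ref{alg:descent} never triggers the fallback.

Suppose that Gain is called. For $v\in[v_*,v_0]$ and $R\in[r,4r]$, we measure how far the level set has receded from the cuts by
\[
\omega_i(v,R)=\min\{\ell_i(z):f(z)\le v,\ \|z-x_0\|\le R\},\qquad\omega=\frac1m\sum_{i=1}^m\omega_i.
\]
These functions do not depend on the random draws. The point $z_*$ is always feasible, so \eqref{eq:cuts} gives $0\le\omega\le d$. Each $\omega_i$ is nonincreasing in both arguments. It is also convex in $R$, by quasiconvexity. It follows that $\omega(v,\cdot)$ is $d/(2r)$-Lipschitz on $[3r,4r]$.

Consider a call $\mathrm{Gain}(a,s)$ that passes line~\ref{ln:done}. Then $v:=v_0-a>v_*$. Assume that $a\ge7s^2$. If the call fails, then $\|f'(y)\|<2s$. By Proposition~\ref{prop:climb} and \eqref{eq:smooth}, the point $z=y+2sn_i$ satisfies
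\[
f(z)\le v+7s^2,\qquad\|z-x_0\|\le R_{a+s^2},\qquad\ell_i(z)\le\omega_i(v,R_a)-s.
\]
A failure therefore implies $\omega_i(v,R_a)-\omega_i(v+7s^2,R_{a+s^2})\ge s$. This difference is nonnegative for every $i$, and each index is drawn with probability at most $2/m$.

Write $\Omega(a)=\omega(v_0-a,R_a)$. Conditionally on the past, Markov's inequality bounds the probability of failure by
\begin{equation}\label{eq:fail}
\frac2s\big(\omega(v,R_a)-\omega(v+7s^2,R_{a+s^2})\big)
\le\frac2s\Big(\Omega(a)-\Omega(a-7s^2)+\frac{4ds^2}K\Big).
\end{equation}
Here we used the Lipschitz bound and $R_{a+s^2}-R_{a-7s^2}=8\Gamma s^2$.

At scale $s$, the argument $a$ is a multiple of $s^2$, and each value occurs at most once. We sum the nonnegative bounds \eqref{eq:fail} over all multiples $a$ with $7s^2\le a\le\min\{v_0-v_*,K-s^2\}$. The differences of $\Omega$ telescope to at most $7d$, and the last terms add up to at most $4d$. Including the seven smaller values of $a$, the expected number of failures at scale $s$ is at most
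\[
7+22d/s\le29d/s.
\]
Markov's inequality and a union bound over the scales complete the proof.
\end{proof}

\subsection{A complete approach}

The final method runs $\mathcal D_0,\mathcal D_1,\mathcal D_2,\dots$ in succession, each starting from the output of the previous one, until it halts.

\begin{theorem}\label{thm:upper}
Let $\beta\in(5/6,1)$. Let $f$ be quasiconvex with an $L$-Lipschitz gradient, and let $f(x_0)-\inf f\le\Delta$. The method above always outputs a point $x$ with $\|f'(x)\|\le\epsilon$. Its expected number of oracle calls is at most
\[
C_\beta\,\big(1+L\Delta/\epsilon^2\big)^\beta,
\]
where $C_\beta$ depends only on $\beta$. The method does not need to know $\Delta$.
\end{theorem}
\begin{proof}
We construct numbers $c_j$ and nondecreasing numbers $g_j$ such that, on every input,
\begin{equation}\label{eq:cost}
\mathbf E[\text{calls made by }\mathcal D_j]\le c_j+g_j\,\mathbf P(\mathcal D_j\text{ halts}).
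\end{equation}
The method halts only once. Therefore \eqref{eq:cost} implies that at most $k$ adaptively chosen runs of $\mathcal D_j$ cost at most $kc_j+g_j\mathbf P(\text{one of them halts})$ in expectation. For $j<j_0$ we take $c_j=2K_j$ and $g_j=0$.

Let $j\ge j_0$. Because of the limit on failures, Gain is called $\mathcal O((d/s)\ln K)$ times at scale $s$. By Proposition~\ref{prop:climb}, the number of oracle calls made outside $\mathcal D_{j'}$ and $\mathcal D_{j-1}$ is at most
\[
W_j=\mathcal O\Big(m+\frac{dr}{s_{\min}^2}\ln^4K\Big)=\mathcal O\big(\Gamma^2K^{5/6}\ln^4K\big)=o(K^\beta).
\]
The number of runs of $\mathcal D_{j'}$ started by Gain is at most
\[
k_j=29q(d/s_{\min})\log_2K=\mathcal O(K^{5/24}\ln K).
\]
The expected cost of the fallback is at most
\[
qc_{j-1}\,\mathbf P(\text{fallback is entered})+g_{j-1}\,\mathbf P(\text{fallback halts}).
\]
On a regular input, the first term is at most $c_{j-1}$ by Proposition~\ref{prop:fallback}. On any other input, the two probabilities are equal. In both cases \eqref{eq:cost} holds with
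\[
c_j=W_j+k_jc_{j'}+c_{j-1},\qquad g_j=g_{j-1}+qc_{j-1}.
\]

Suppose that $c_l\le AK_l^\beta$ for all $l<j$, where $A\ge1$. Since $K_{j'}\le qK^{3/4}$,
\[
\frac{c_j}{AK^\beta}\le o(1)+\mathcal O\big(K^{5/24-\beta/4}\ln K\big)+q^{-\beta}.
\]
We have $\beta/4>5/24$ and $q^{-\beta}<1/2$. The right-hand side is thus at most $1$ for all $j$ beyond a threshold that does not depend on $A$. Choosing $A$ to cover the smaller indices gives $c_j=\mathcal O(K_j^\beta)$, and then $g_j=\mathcal O(K_j^\beta)$.

Finally, once $K_j>\kappa$, the decrease in \eqref{eq:contract} is impossible, so $\mathcal D_j$ must halt. Summing the geometric series of expected costs gives the result.
\end{proof}

The separation persists when the initial condition is a bound on the distance to a minimizer.

\begin{corollary}\label{cor:dist}
Consider quasiconvex functions with $L$-Lipschitz gradient that have a minimizer within a known distance $R_0$ of $x_0$, and let $\lambda=LR_0/\epsilon$ be large. The dimension-free deterministic complexity lies between $\Omega(\lambda/\ln^5\lambda)$ and $\mathcal O(\lambda)$. For every $\gamma>0$, a randomized method needs $\mathcal O(\lambda^{10/11+\gamma})$ calls in expectation.
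\end{corollary}
\begin{proof}
In the proof of Theorem~\ref{thm:lower}, the minimizer $-QD(2N)$ has norm at most $2N\bar V$. That instance therefore has $\lambda\le CN\ln^5N$, which gives the lower bound.

For the upper bounds, run \eqref{eq:ngm} with $r=R_0$, and let $x^*$ be the minimizer. By \eqref{eq:regret}, some index satisfies $0\le\ell_i(x^*)\le R_0/\sqrt m$. For every $t>\ell_i(x^*)$, \eqref{eq:qc} and \eqref{eq:smooth} give
\[
f(y_i)<f(x^*+tn_i)\le f(x^*)+Lt^2/2.
\]
The best of the $m$ points is thus a starting point with $\kappa\le\lambda^2/(2m)$. We continue either with the Gradient Method, taking $m=\lceil\lambda\rceil$, or with Theorem~\ref{thm:upper}, taking $m=\lceil\lambda^{2\beta/(1+\beta)}\rceil$ and $\beta$ close to $5/6$.
\end{proof}

\section{Discussion}

Table~\ref{tab:summary} places our results between the two classical cases. For deterministic methods, convex level sets are worth at most a logarithmic factor over having no structure at all. For randomized methods, they are worth a polynomial factor.

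\begin{table}[h]
\centering
\caption{Dimension-free number of oracle calls needed to reach $\|f'(x)\|\le\epsilon$}\label{tab:summary}
\begin{tabular}{lll}\toprule
Smooth class & Deterministic & Randomized\\ \midrule
Convex~\cite{KF,CDHS2} & $\Theta(\kappa^{1/2})$ & $\mathcal O(\kappa^{1/2})$\\
Quasiconvex (this work) & $\Omega(\kappa/\ln^5\kappa)$, $\mathcal O(\kappa)$ & $\mathcal O(\kappa^{5/6+\gamma})$ for all $\gamma>0$\\
General~\cite{CDHS1} & $\Theta(\kappa)$ & $\Theta(\kappa)$\\ \bottomrule
\end{tabular}
\end{table}

Theorem~\ref{thm:lower} marks the limit of the approach in~\cite{Flo} and of the methods it recovers. They use convexity of the function \emph{values} in an essential way. No deterministic choice of weights, however adaptive, carries a polynomial speed-up over to quasiconvex problems.

A growth condition of Polyak--\L{}ojasiewicz type does not change this. On its initial level set, the instance in Theorem~\ref{thm:lower} satisfies $f-\min f\le\frac32N\zeta'(h)^2\le\frac32N\bar V^2\|f'\|^2$. This is the Polyak--\L{}ojasiewicz inequality with a condition number of $\mathcal O(N\ln^5N)$. Yet the residual stays above one third of its initial value for $N$ calls.

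Our results have limitations. We have not determined the optimal randomized exponent, and we do not claim that it is $5/6$. The factor $\ln^5\kappa$ in the deterministic bound is probably not sharp. The randomized method is designed to establish a complexity bound: it needs $L$ and $\epsilon$, stores many cuts, has large constants and has not been tested numerically. A practical parameter-free version, and an extension to constrained problems, are left for future work.

\appendix

\section{Proof of Lemma~\ref{lem:max}}\label{app:max}

We use the rising sun argument of F.~Riesz. Let $m=\mathcal M\mu(t)$ and $\lambda>m$. For $s\le t$ define
\[
G(s)=\lambda(t-s)-\int_s^t\mu\ \ge\ (\lambda-m)(t-s),\qquad\underline G(s)=\inf_{s'\le s}G(s').
\]
We have $\mathcal M\mu(s)>\lambda$ exactly when $G(s)>G(s')$ for some $s'<s$. Hence
\[
E:=\{s\in(a,t):\mathcal M\mu(s)>\lambda\}=\{s\in(a,t):G(s)>\underline G(s)\}.
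\]
This set is open, and $\underline G$ is locally constant on it. Since $G'\ge-\lambda$ almost everywhere, the nonincreasing function $\underline G$ is $\lambda$-Lipschitz. Using $\underline G(t)=0$, we obtain
\[
(\lambda-m)(t-a)\le\underline G(a)-\underline G(t)\le\lambda\,(t-a-|E|).
\]
Thus $|E|\le m(t-a)/\lambda$. Integrating this bound on the distribution function, with $\lambda=u^2$, gives
\[
\int_a^t\sqrt{\mathcal M\mu}\le(t-a)\Big(\sqrt m+\int_{\sqrt m}^\infty\frac m{u^2}\,du\Big)=2(t-a)\sqrt m.\qquad\qed
\]

\end{document}
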